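\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\SO}{\mathit{SO}}
\newcommand{\Js}{J^{\sharp}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}

\title{The instanton homology of the dodecahedral web}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kronheimer and Mrowka proved a non-vanishing theorem for their $\SO(3)$ instanton homology of webs, and conjectured that for a planar web its dimension is the number of Tait colorings. We disprove the conjecture. The dodecahedral web has $60$ Tait colorings, and its instanton homology has dimension $64$. We also determine the effect of inserting a dodecahedron at a vertex of an arbitrary web. It follows that the conjecture fails, by an exponentially large factor, for almost all $3$-connected planar webs.
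\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{Statement of results}

A \emph{web} is a trivalent graph embedded in $\R^3$. In \cite{KM}, Kronheimer and Mrowka attach to a web $K$ a finite-dimensional vector space $\Js(K)$ over $\F=\mathbb{Z}/2$, and prove that it is non-zero unless $K$ has an embedded bridge. Let $\tau(K)$ be the number of Tait colorings of $K$, that is, of proper $3$-colorings of its edges. For planar webs they proposed the sharp statement
\begin{equation}\label{eq:conj}
\dim\Js(K)=\tau(K)
\end{equation}
\cite[Conjecture 1.2]{KM}, which would turn the non-vanishing theorem into a proof of the four-color theorem. They later proved the inequality
\begin{equation}\label{eq:lower}
\dim\Js(K)\ge\tau(K)
\end{equation}
for all planar webs \cite{KMdef}. We show that \eqref{eq:conj} is false.

\begin{theorem}\label{thm:main}
Let $D$ be the $1$-skeleton of the regular dodecahedron. Then $\tau(D)=60$ and $\dim\Js(D)=64$.
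\end{theorem}

No planar web with fewer vertices is a counterexample (see section~\ref{sec:triangles}). Theorem~\ref{thm:main} is a special case of a formula that applies to spatial webs as well. Given a web $K$ and a vertex $w$, remove small balls around $w$ and around a vertex of $D$, and glue the two $3$-pointed boundary spheres. We write $K\#D$ for any web obtained in this way. It has $\tau(K\#D)=10\,\tau(K)$.

\begin{theorem}\label{thm:sum}
Let $u_1,u_2$ be the dot operators on $\Js(K)$ for two of the edges at $w$. Let $k$ be the dimension of $\ker u_1\cap\ker u_2$, and let $k'$ be the codimension of $\im u_1+\im u_2$. Then
\[
\dim\Js(K\#D)=10\dim\Js(K)+2k+2k'\ \ge\ \tfrac{32}{3}\dim\Js(K).
\]
\end{theorem}

This gives a lower bound that exceeds both the non-vanishing theorem and \eqref{eq:lower} by an exponential factor.

\begin{corollary}\label{cor:random}
If a planar web $K$ is obtained from a bridgeless planar web by inserting dodecahedra at $m$ vertices, then
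\[
\dim\Js(K)\ge(16/15)^m\max\{\tau(K),1\}.
\]
There is a constant $c>0$ such that a uniformly random rooted $3$-connected planar web with $2n$ vertices satisfies $\dim\Js(K)\ge e^{cn}\max\{\tau(K),1\}$ with probability tending to $1$.
\end{corollary}

In section~\ref{sec:further} we deduce that $\Js(D)$ is not spanned by the classes of foams, which answers a question from \cite[section 8.2]{KM}.

\subsection{Earlier work}

The dodecahedron has been the test case for \eqref{eq:conj} from the start. Its representation variety is described, without proof, in \cite[section 2]{KM}. That description and \eqref{eq:lower} gave the range $60\le\dim\Js(D)\le68$. The combinatorial counterpart $J^\flat$ suggested in \cite{KM} was constructed by Khovanov and Robert \cite{KR}. Boozer's computations \cite{B1} suggest that $J^\flat(D)$ has dimension $58$, and he showed in \cite{B2} that $J^\flat$ and $\Js$ are different functors. For the gauge group $\mathit{SU}(3)$, the analogue of \eqref{eq:conj} is a theorem \cite{KMsu3}.

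A proof of \eqref{eq:conj} is claimed in the preprint \cite{Zh}. It rests on an invariance under virtual Reidemeister moves that is asserted by analogy with the oriented $\mathfrak{sl}_3$ theory. Theorem~\ref{thm:main} contradicts that claim.

\subsection{Remarks about the proof}

The web $D$ has ten flat connections coming from Tait colorings, and two fully irreducible ones. The latter two are exchanged by the reflection $r$ in the sphere containing $D$, and the main question is whether they cancel in the instanton complex. Combined with reversal of time, $r$ acts on the instantons that join them. An index calculation shows that this involution has no fixed points in the relevant dimension, because a dodecahedron does not have four pairwise disjoint faces. So the instantons occur in pairs. Algebraically, the differential defines an alternating form, much as in the theory of the semi-characteristic \cite{LMP}.

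Together with a rotation of order $3$, this leaves two possibilities for a reduced version of the complex. One gives $\dim\Js(D)=64$ and the other gives at least $68$. We exclude the second by using the exact triangles of \cite{KMtri} to prove an upper bound of $66$. No computer calculation is used.

\subsection{Outline of the paper}

Section~\ref{sec:rep} determines the flat connections. Section~\ref{sec:complex} studies the reduced complex, and section~\ref{sec:excision} relates it to $\Js$. Section~\ref{sec:upper} proves the upper bound, and section~\ref{sec:proofs} completes the proofs. We use the terminology of \cite{KM}, and the compactness, gluing and perturbation theory developed there and in \cite{KMsing}. Homology has coefficients in $\F$, and complexes are ungraded.

\section{The representation variety}\label{sec:rep}

\subsection{Labelings}\label{sec:labelings}

Let $K$ be a web on the equator $S^2\subset S^3$, and fix a face $f_0$. Let $\gamma_f$ be the loop that passes down through the face $f$ and returns through $f_0$. The $\gamma_f$ with $f\ne f_0$ freely generate $\pi_1(S^3\setminus K)$, and an edge between $f$ and $f'$ has meridian $\gamma_f\gamma_{f'}^{-1}$. Regard $\SO(3)$ as the space of lines in the quaternions. Then $gh^{-1}$ has order $2$ exactly when the lines $g$ and $h$ are orthogonal.

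Define a \emph{labeling} to be a choice of a line in $\R^4$ for each face, such that adjacent faces have orthogonal lines. The homomorphisms to $\SO(3)$ that send meridians to involutions are the labelings in which $f_0$ has the real axis. The flat bifold connections are therefore the labelings modulo $\SO(4)$. Such a connection is non-degenerate when every first-order deformation of the labeling comes from $\mathfrak{so}(4)$. The connections with holonomy the Klein group $V_4$ are the $4$-colorings of the faces, up to permutation of the colors. Each accounts for six Tait colorings.

The same description applies to a closed foam in $S^3\subset S^4$, with the complementary regions in $S^3$ in place of the faces.

\subsection{The dodecahedron}

The \emph{ends} of an edge of $D$ are the two faces that meet it in a single point. Fix an edge, with sides $p_1,p_2$ and ends $x,y$. We name the other faces $x',y',q_i,x_i,y_i$, for $i=1,2$, so that the adjacencies are
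\begin{equation}\label{eq:names}
\begin{gathered}
p_1\sim p_2,\quad q_1\sim q_2,\quad x\sim x',\quad y\sim y',\quad x_i\sim y_i,\\
p_i\sim x,y,x_i,y_i,\qquad q_i\sim x',y',x_i,y_i,\qquad x_i\sim x,x',\qquad y_i\sim y,y'.
\end{gathered}
\end{equation}
We use the same letter for a face and its line. The list in the next proposition is the one announced in \cite{KM}.

\begin{proposition}\label{prop:rep}
The flat bifold connections for $(S^3,D)$ are ten $V_4$ connections and two fully irreducible connections. All are non-degenerate.
\end{proposition}

\begin{proof}
\emph{Case 1: the ends of some edge have the same line.} Suppose $x=y$. Then $p_i,x_i,y_i$ is an orthogonal frame of $x^\perp$, so $q_i$ lies in the span of $x$ and $p_i$. Since $p_1\perp p_2$ and $q_1\perp q_2$, we have $q_i=p_i$ for some $i$, say $i=1$. This forces $x'=y_1$, $y'=x_1$ and $q_2=x$. Now $x_2$ lies in the span of $p_1,x_1$, and $y_2$ in the span of $p_1,y_1$. As they are orthogonal,
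\[
(x_2,y_2,p_2)=(x_1,p_1,y_1)\quad\text{or}\quad(p_1,y_1,x_1).
\]
Allowing for the choice of $i$, we find four labelings with $x=y$. Each is a $4$-coloring that uses every color three times, and any two faces of the same color are the ends of a unique edge. There are therefore $30\cdot4/12=10$ labelings in this case.

\emph{Case 2: no edge has this property.} Let $s_e>0$ be the squared sine of the angle between the ends of $e$. Consider a face, with the lines $\ell_0,\dots,\ell_4$ of its neighbors in cyclic order and the corresponding numbers $s_0,\dots,s_4$ on its edges. In suitable orthonormal coordinates on the complement of its own line,
\begin{equation}\label{eq:normal}
\begin{gathered}
\ell_0=(1,0,0),\qquad \ell_1=(0,1,0),\\
\ell_2=(\sqrt{1-s_1},0,\sqrt{s_1}),\qquad \ell_4=(0,\sqrt{1-s_0},\sqrt{s_0}).
\end{gathered}
\end{equation}
So $1-s_3=s_0s_1$, and cyclically. In particular $s_e<1$. The positive numbers $Y_e=s_e/(1-s_e)$ thus satisfy $Y_{i-1}Y_{i+1}=1+Y_i$ around every face. (This is the relation of Gauss's \emph{pentagramma mirificum}.)

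If edges $a,b,c$ meet at a vertex, put $t(a,b)=(Y_aY_b/Y_c)^{1/2}$, so that $Y_a=t(a,b)t(a,c)$. Now let $e$ meet $a,c$ at one endpoint and $b,d$ at the other, with $a,e,b$ on a common face. From $Y_aY_b=1+Y_e=Y_cY_d$ we get $t(a,e)=t(e,d)$ and $t(c,e)=t(e,b)$. So $t$ is constant along each of the six Petrie polygons, the closed paths that turn alternately left and right. Moreover,
\[
1+1/Y_e=Y_aY_b/Y_e=t(a,c)\,t(b,d).
\]
The Petrie polygons through the corners $(a,c)$ and $(b,d)$ are distinct, because these decagons have no chords. Any two of them share an edge, so the right-hand side is $Y_{e'}$ for some edge $e'$. The finite set of values $Y_e$ is therefore permuted by $Y\mapsto1+1/Y$. The only positive periodic point of this map is the golden ratio $\varphi$, so $Y_e=\varphi$ for all $e$.

These values determine the labeling up to $O(4)$. Indeed, \eqref{eq:normal} determines the line $\ell$ of one face together with $\ell_0,\dots,\ell_4$. The other face adjacent to $\ell_i$ and $\ell_{i+1}$ has the form $\sqrt{1-s}\,\ell\pm\sqrt{s}\,n_i$, where $n_i$ is a unit normal to $\ell,\ell_i,\ell_{i+1}$. Orthogonality of consecutive faces in this ring determines the relative signs, and the reflection $\ell\mapsto-\ell$ accounts for the overall sign. The last face is then determined by its neighbors.

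Such a labeling exists, by a variant of Lov\'asz's umbrella \cite{Lov}. Galois conjugation of the standard icosahedron gives unit vectors $v_f\in\R^3$ whose inner products are $-1/\sqrt5$ for adjacent faces, and $1/\sqrt5$ or $-1$ for the other pairs. Take the lines spanned by $(5^{-1/4},v_f)$. They span $\R^4$, and non-adjacent faces have non-orthogonal lines, so the stabilizer of this labeling in $O(4)$ is $\pm1$. It therefore gives two $\SO(4)$-orbits, both fully irreducible.

\emph{Non-degeneracy.} The uniqueness argument in Case 2 divides by, and takes square roots of, positive quantities only. It therefore applies to deformations of these labelings over $\R[\epsilon]/\epsilon^2$. The map $Y\mapsto1+1/Y$ has derivative $-\varphi^{-2}$ at $\varphi$, so we again obtain $Y_e=\varphi$, and the deformation is trivial.

At a $4$-coloring, a first-order deformation gives a number $t_{f,j}$ for each face $f$ and each color $j$ other than its own. The constraints are $t_{f,j}+t_{f',i}=0$ for adjacent faces $f,f'$ of colors $i,j$. So there is one parameter for each component of each of the six two-colored subgraphs of the dual graph. If one of these subgraphs were disconnected, rotating one component in the plane of its two colors would give infinitely many inequivalent labelings. We have seen that there are only twelve. Hence there are six parameters, all accounted for by $\mathfrak{so}(4)$.
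\end{proof}

\section{The reduced complex}\label{sec:complex}

\subsection{Marking at a vertex}

Let $\check Y$ be the bifold $(S^3,D)$, with a metric invariant under the rotations of $D$ and the reflection $r$ in $S^2$. Let $\mu_v$ be the marking data given by the trivial bundle on a small round ball $U_v$ about a vertex $v$. It is strong \cite[Lemma 2.3]{KM}. The group
\[
V=H^1(U_v\setminus D)\cong V_4
\]
acts on the space $\cB=\cB_l(\check Y;\mu_v)$ by changing the marking. The quotient is the space of unmarked connections, and the stabilizers are their automorphism groups. We write $V$ multiplicatively and set
\[
\Lambda=\F[V],\qquad \m=\text{the augmentation ideal},\qquad N=\sum_{g\in V}g .
\]
Thus $\m^2=\F N$ and $\m^3=0$. By Proposition~\ref{prop:rep}, the Chern--Simons functional has $18$ critical points in $\cB$, all non-degenerate: ten fixed points of $V$ and two free orbits.

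Call a cylinder function \emph{admissible} if it is formed from a function on $\SO(3)^j$ that vanishes near the tuples with non-trivial centralizer and near the holonomy tuples of the flat connections. These functions are $V$-invariant. Let $\cB^\circ$ be the set of fully irreducible, non-flat connections. The admissible functions separate points and tangent vectors on $\cB^\circ/V$, and they vanish near the complement of $\cB^\circ$. In this section, perturbations are small combinations of admissible functions, with coefficients that may depend on $t$ in a bounded interval. They do not change the critical set.

\begin{lemma}\label{lem:free}
A non-constant finite-energy solution $A(t)$ of the perturbed equations on $\R\times\check Y$ lies in $\cB^\circ$ for all $t$.
\end{lemma}

\begin{proof}
If $A(t_0)$ is flat, then $A$ is constant by unique continuation. If $A(t_0)$ is fixed by some $g\ne1$, then so is $A$, for the same reason. In that case $A$ solves the unperturbed equations, and its curvature is an $L^2$ harmonic form with values in a flat real line bundle. On a cylinder such a form is zero, by separation of variables.
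\end{proof}

The constant solutions are regular. So the usual transversality argument \cite{Don,KMsing}, applied on $\cB^\circ/V$, gives a $V$-invariant perturbation $\pi$ for which the moduli spaces of index at most $2$ are regular. By the argument of \cite[section 3.3]{KM}, we may take $\pi$ to be a finite sum. We obtain a complex of $\Lambda$-modules $(C,d)$ which computes $J(\check Y;\mu_v)$, with
\[
C=\Lambda^2\oplus W,\qquad W=\F^{10}.
\]

\begin{lemma}\label{lem:triangular}
For a small, regular, time-dependent perturbation, the matrix that counts solutions of index $0$ is invertible. In particular, $(C,d)$ is independent of the small perturbation $\pi$, up to $\Lambda$-linear isomorphism.
\end{lemma}

\begin{proof}
The index of a loop in $\cB$ is eight times its action. So all paths of index $0$ from a critical point $z$ to a critical point $z'$ have the same action, of the form $\varrho(z)-\varrho(z')$ for some real function $\varrho$. By compactness, when the perturbation is small, a non-constant solution of index $0$ has positive action. The matrix is therefore triangular with respect to $\varrho$, with the constant solutions giving the identity on the diagonal.
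\end{proof}

\subsection{The index of a symmetric solution}

The reflection $r$ acts on $\cB$ as an involution that reverses the Chern--Simons functional. It commutes with $V$, because it preserves each edge at $v$. Consider perturbations $\pi_t$ with
\begin{equation}\label{eq:sym}
\pi_t=\pi\ \ (t\le-2),\qquad \pi_t=0\ \ (|t|\le1),\qquad \pi_{-t}=-\pi_t\circ r .
\end{equation}
The equations are then invariant under $R(t,y)=(-t,ry)$. We call a non-constant solution \emph{symmetric} if it is fixed by $gR$ for some $g\in V$.

For a symmetric solution $A$, the map $R$ lifts to the $\SO(3)$ bundle $E$, preserving $A$. The lift is an involution, because $A$ has no automorphisms. The linearized operator with gauge fixing splits into an invariant and an anti-invariant part, with indices $\ind^+$ and $\ind^-$.

\begin{lemma}\label{lem:index}
For a symmetric solution, $\ind^--\ind^+\in\{0,3,6,9\}$.
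\end{lemma}

\begin{proof}
The operator is $\partial_t+P_t$, where $P_t$ is the extended Hessian on $(\Omega^0\oplus\Omega^1)(\check Y;E)$. We have $P_{-t}=-\sigma P_t\sigma$, where $\sigma(\phi,a)=(-r^*\phi,r^*a)$. If we alter the path $P_t$, keeping this symmetry and keeping $P_0$ fixed, both indices change by the same spectral flow. We may therefore take $P_t=P_0+\psi(t)\Pi$, where $\Pi$ is the projection to $\ker P_0$ and $\psi$ is an odd function equal to $1$ for large $t$. The resulting operator is surjective, with kernel $e^{-\int\psi}\ker P_0$. Hence $\ind^+-\ind^-$ is the trace of $\sigma$ on $\ker P_0$. This is the index of $P_0$ from the $+1$ to the $-1$ eigenspace of $\sigma$.

Since $r$ reverses orientation, the Hodge star identifies these eigenspaces with the $r$-invariant forms of odd and of even degree respectively. It identifies $P_0$ with $d_{A(0)}+d_{A(0)}^*$, up to signs. So $\ind^--\ind^+$ is the index of the Euler characteristic operator of the mirrored dodecahedron $\check Y/r$, with coefficients in $E$. By the orbifold Gauss--Bonnet formula, a case of \cite{Kaw}, this is
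\[
\sum_{c}(-1)^{\dim c}\dim E^{G_c}.
\]
Here $c$ runs over the cells of the solid dodecahedron, and $E^{G_c}$ is the subspace of the fiber fixed by the local group of $c$.

Along each face, the reflection acts on the fiber either trivially or by a half-turn. Let $S$ be the set of faces where it acts trivially. The product of the reflections in two adjacent faces is the meridian of their common edge, which acts non-trivially. So no two faces of $S$ are adjacent, and therefore $|S|\le3$.

The fixed subspace has dimension $3$ on the $3$-cell and on the faces of $S$, and dimension $1$ on the other faces. It has dimension $1$ on the $5|S|$ edges of the faces of $S$. On the other edges and at the vertices, the image of $G_c$ contains $V_4$ and the fixed subspace is zero. The sum is
\[
-5|S|+(12+2|S|)-3=9-3|S|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:transverse}
There is a small perturbation satisfying \eqref{eq:sym} for which all solutions of index at most $1$ are regular, and no solution of index $1$ is symmetric.
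\end{lemma}

\begin{proof}
The argument follows the treatment of involutions in \cite{KS}. We can choose $\pi_t$ freely for $t\in(-2,-1)$. Fix $t_0$ in this interval. If a non-constant solution $A$ is not symmetric, then $A(t_0)$ and $rA(-t_0)$ are distinct points of $\cB^\circ/V$, by unique continuation. We can perturb near the first without affecting the second, so no non-zero cokernel element is orthogonal to all perturbations. If $A$ is symmetric, the same conclusion holds for invariant cokernel elements.

For generic $\pi_t$, it follows that the solutions which are not symmetric are regular, and that at symmetric solutions the invariant part of the operator is surjective. The latter have $\ind^+\ge0$. By Lemma~\ref{lem:index}, their total index is either $0$ or at least $2$, and it is $0$ only if $\ind^+=\ind^-=0$.

There are thus no solutions of negative index. Breaking and bubbling lower the index, so the symmetric solutions of index $0$ form a finite set, which persists under small changes of $\pi_t$. Suppose that at one of them, $A$, the anti-invariant operator has a kernel element $\xi\ne0$ and a cokernel element $\eta\ne0$. Choose an admissible $h$ whose derivative is non-zero on both $\xi(t_0)$ and $\eta(t_0)$, and a narrow bump function $\beta\ge0$ at $t_0$. Add to $\pi_t$ a small multiple of
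\[
\beta(t)\bigl(h-h(A(t))\bigr)^2,
\]
together with its mirror image. The gradient of this term is a bounded multiple of that of $h$, so it obeys the usual estimates and vanishes off $\cB^\circ$. It also vanishes along $A$, so $A$ remains a solution. The change in the linearization pairs $\xi$ with $\eta$ to give a non-zero multiple of $\int\beta\,dh(\xi)\,dh(\eta)\,dt\ne0$. So the dimension of the kernel drops.

After finitely many such steps, all symmetric solutions of index $0$ are regular. This condition is open, and a final generic change makes the non-symmetric solutions regular again.
\end{proof}

\subsection{An alternating form}

\begin{proposition}\label{prop:form}
There is a non-degenerate, symmetric, $V$-invariant bilinear form $B$ on $C$ such that
\[
B(dz,z')=B(z,dz')\qquad\text{and}\qquad B(dz,gz)=0
\]
for all $z,z'\in C$ and $g\in V$.
\end{proposition}

\begin{proof}
Use the perturbation of Lemma~\ref{lem:transverse}. For critical points $z,z'$, let $\cM_i(z,z')$ be the space of solutions of index $i$ from $z$ to $rz'$, and put $B(z,z')=\#\cM_0(z,z')$. The form is $V$-invariant, and it is non-degenerate by Lemma~\ref{lem:triangular}. It is symmetric because $R$ identifies $\cM_i(z,z')$ with $\cM_i(z',z)$.

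Bubbling on a cylinder lowers the index by at least $2$. So the ends of the $1$-manifold $\cM_1(z,z')$ come from breaking at $-\infty$ or at $+\infty$. These two kinds are counted by $B(dz,z')$ and $B(z,dz')$, which gives the first identity.

The involution $gR$ acts on $\cM_1(z,gz)$. The action is free, by Lemma~\ref{lem:transverse}, and it exchanges the two kinds of end. The quotient is a $1$-manifold whose ends are counted by $B(dz,gz)$. This proves the second identity for critical points. It follows for all $z$, because $B(dz,gz')$ is symmetric in $z$ and $z'$.
\end{proof}

\subsection{The structure of the complex}

Write $[\Lambda\to\F]$ for the complex $\Lambda\oplus\F$ whose differential is the augmentation, and $[\F\to\Lambda]$ for the one with differential $1\mapsto N$.

\begin{proposition}\label{prop:two}
The complex $(C,d)$ is isomorphic to one of the following, where the first summand has zero differential:
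\begin{enumerate}
\item[\rm(i)] $\F^8\oplus[\Lambda\to\F]\oplus[\F\to\Lambda]$;
\item[\rm(ii)] $\F^{10}\oplus(\Lambda^2,Na)$, for some $2\times2$ matrix $a$ over $\F$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the image of $d$ lies in the fixed subspace $C^V=NC\oplus W$.} Put $\bar\Lambda=\Lambda/N$ and $\bar C=C/C^V=\bar\Lambda^2$, with induced differential $\bar d$. The form
\[
\hat B(z,z')=\sum_{g\in V}B(z,gz')\,g
\]
is symmetric and $\Lambda$-bilinear. We have $\hat B(z,C)\subset\F N$ if and only if $z\in C^V$. So $\hat B$ descends to a perfect $\bar\Lambda$-valued pairing on $\bar C$. By Proposition~\ref{prop:form}, the form $\hat B(\bar dz,z')$ has matrix $\left(\begin{smallmatrix}0&q\\q&0\end{smallmatrix}\right)$ for some $q\in\bar\Lambda$. Hence $\bar d$ is $q$ times an invertible matrix.

Since $\bar d^2=0$, we have $q\in\m/N$. The annihilator of the cokernel of $\bar d$ is then $\{0,q\}$, so $q$ is an isomorphism invariant of $(C,d)$. By Lemma~\ref{lem:triangular}, it is fixed by the rotation of order $3$ about $v$. But this rotation permutes the three non-zero elements $1+g$ of $\m/N$ cyclically. So $q=0$.

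\emph{Step 2: a relation between the remaining terms.} The group $V$ acts freely on the trajectories between two of its fixed points, by Lemma~\ref{lem:free}. So the component of $d$ from $W$ to $W$ is zero. Let $U=\F^2$ be spanned by one critical point from each free orbit. We can now write
\[
d\alpha=Na(\alpha)+b(\alpha),\qquad dw=Nc(w)\qquad(\alpha\in U,\ w\in W),
\]
for linear maps $a:U\to U$, $b:U\to W$ and $c:W\to U$.

We claim that $bc=0$. (Compare the maps to and from the trivial connection in \cite{Don}.) Let $w,w'$ be fixed critical points. The trajectories of index $2$ from $w$ to $w'$, modulo translation, form a $1$-manifold with a free action of $V$. The number of its ends is therefore divisible by $8$. By \cite[section 3.3]{KM}, bubbling contributes no ends if $w\ne w'$, and four ends for each of the $20$ vertices if $w=w'$. Breaking at a fixed point contributes a multiple of $16$. Breaking at the free orbits contributes four times an integer whose parity is the matrix entry of $bc$. So this entry is zero.

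\emph{Step 3: linear algebra.} The rank of $b$ is that of $d:C\to C/NC$. The rank of $c$ is that of $d$ on $\ker N=\m C\oplus W$, because $d(\m C)=0$. These two maps are adjoint with respect to $B$, so $b$ and $c$ have the same rank. Since $bc=0$, this rank is $0$ or $1$. If it is $0$, we are in case (ii).

Suppose it is $1$. Then $d$ has rank $2$ or $3$. The form $B(dz,z')$ is alternating, so the rank is $2$. Choose a basis $\alpha_1,\alpha_2$ of $U$ with $\alpha_2$ spanning $\ker b=\im c$. Put $w_1=d\alpha_1$, and choose $w_2\in W$ with $dw_2=N\alpha_2$. The image of $d$ is spanned by $w_1$ and $N\alpha_2$, and $w_1\notin NC$. So $d\alpha_2$ is a multiple of $N\alpha_2$. After adding a multiple of $w_2$ to $\alpha_2$, we have $d\alpha_2=0$. The summands in (i) are now a complement of $b(\alpha_1)$ in $\ker c$, the subcomplex $\Lambda\alpha_1\oplus\F w_1$, and the subcomplex $\F w_2\oplus\Lambda\alpha_2$.
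\end{proof}

\section{Excision}\label{sec:excision}

\subsection{Free complexes}\label{sec:freecx}

Let $Q$ be a finitely generated free $\Lambda$-module with a differential, and put $\bar H(Q)=H(Q/\m Q)$. Choose generators $g_1,g_2$ of $V$. In a basis of $Q$ we have
\[
d=d_0+(1+g_1)u_1+(1+g_2)u_2+Nu_{12},
\]
where $d_0,u_1,u_2,u_{12}$ are matrices over $\F$. The $u_i$ induce commuting operators on $\bar H(Q)$. These are the connecting maps in the Gysin sequences of two intermediate double covers, so they are natural in $Q$.

If $d_0\ne0$, then some basis element and its image under $d$ span a contractible free summand. Removing such summands, we see that $Q$ is homotopy equivalent to a \emph{minimal} complex, one with $d_0=0$.

Suppose $Q$ is minimal, so that its rank is $n=\dim\bar H(Q)$. Define $k$ and $k'$ from $u_1,u_2$ as in Theorem~\ref{thm:sum}. The differential has rank $n-k'$ on $\m Q$ and rank $n-k$ on $Q/NQ$. Its rank on $Q$ is at most $2n-k'$. So
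\begin{equation}\label{eq:ranks}
\dim H(\m Q)=n+2k',\qquad \dim H(Q/NQ)=n+2k,\qquad \dim H(Q)\ge2k'.
\end{equation}

\begin{lemma}\label{lem:nil}
Let $Q\to Q'$ be a $\Lambda$-linear quasi-isomorphism of finitely generated free complexes. If $u_1$ and $u_2$ are nilpotent on $\bar H(Q)$ and $\bar H(Q')$, then $\bar H(Q)\cong\bar H(Q')$.
\end{lemma}

\begin{proof}
The mapping cone is acyclic, so its minimal model has $k'=0$ by \eqref{eq:ranks}. On $\bar H$ of the cone, the $u_i$ commute and are nilpotent, by the long exact sequence. So $k'=0$ implies that this space is zero.
\end{proof}

\subsection{Sums at a vertex}

Recall that $\Js(K)$ is defined by adding to $K$ a distant Hopf link with strong marking data. Given a vertex $w$ of $K$, mark a ball about $w$ as well. This gives a $V$-covering of the space of connections \cite[Lemma 2.4]{KM}. Pulling back a good perturbation, we obtain a free complex $Q(K)$ with $\bar H(Q(K))=\Js(K)$. The intermediate double covers are those which define the dots on the three edges at $w$ \cite[section 3.5]{KM}. So $u_1$ and $u_2$ are dot operators. In particular $u_i^3=0$ \cite[Proposition 5.2]{KM}.

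\begin{proposition}\label{prop:kunneth}
There is an isomorphism $\Js(K\#D)\cong H\bigl(C\otimes_\Lambda Q(K)\bigr)$.
\end{proposition}

\begin{proof}
The excision theorem \cite[Theorem 4.2]{KM} says that instanton homology is unchanged when two components are cut and reglued along separating $3$-pointed spheres in the marked region. The isomorphism is induced by the standard excision cobordism, as in \cite{KMunknot}. Apply this to the spheres around $v$ and $w$. The outgoing components are a theta graph, whose complex is $\F$, and $K\#D$ with its Hopf link, marked also on a collar of the summing sphere. The complex $Q'$ of the second component is free, with $\bar H(Q')=\Js(K\#D)$, and its operators $u_i$ are again dot operators.

The marked region of the cobordism has a component that is the product of the three-punctured sphere with a disk. So $V$ acts on the marked connections over the cobordism, compatibly with its actions at all four ends. This action is free, because the marking along the Hopf link is strong by itself. We use invariant perturbations at the ends; for the theta graph these exist by the argument of Lemma~\ref{lem:free}. Since the action is free, we can achieve transversality on the cobordism invariantly too. We obtain a quasi-isomorphism
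\[
C\otimes_\F Q(K)\longrightarrow Q'
\]
which is $\Lambda$-linear for the diagonal action on the left.

The left-hand side is free, and its quotient by $\m$ is $C\otimes_\Lambda Q(K)$. By Lemma~\ref{lem:nil}, it remains to check that its operators $u_i$ are nilpotent. We may take $Q(K)$ minimal, of rank $n$, with differential $\sum_g d_g\,g$ for matrices $d_g$ over $\F$. Let $\chi_1,\chi_2:V\to\F$ be dual to $g_1,g_2$. On $C\otimes_\Lambda Q(K)=C^n$, the operator $u_i$ is given by the matrix $\sum_g\chi_i(g)d_g\,g$ over $\Lambda$. Modulo the nilpotent ideal $\m$, this is the dot operator on $\Js(K)$. So it is nilpotent.
\end{proof}

For the planar theta graph $\theta$, we use two known facts. First, $\Js(\theta)$ is free of rank one over the $6$-dimensional algebra
\begin{equation}\label{eq:flag}
\mathcal{A}=\F[u_1,u_2]/(u_1^2+u_1u_2+u_2^2,\ u_1^2u_2+u_1u_2^2),
\end{equation}
the cohomology of the flag manifold of $\R^3$ \cite[section 5.2]{KM}. Second, $H(Q(\theta))=I^\sharp(\theta)$ has dimension $4$ \cite[Theorem 1.4]{Xie}.

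\begin{corollary}\label{cor:68}
In case {\rm(ii)} of Proposition~\ref{prop:two}, we have $\dim\Js(D)\ge68$.
\end{corollary}

\begin{proof}
Let $Q$ be a minimal model of $Q(\theta)$. As $\theta\#D=D$, we have
\[
\dim\Js(D)=60+\dim H(Q^2,d+Na).
\]
The reduction modulo $\m$ of a cycle in $Q$ is killed by $u_1$ and $u_2$. It lies in the top degree of $\mathcal A$, and hence in $\im u_1+\im u_2$. So $N\ker d\subset d(\m Q)$. Let $\lambda$ be a linear right inverse to $d:\m Q^2\to d(\m Q^2)$. Since $N\lambda=0$, the map $z\mapsto z+\lambda(Naz)$ is an injection of $\ker d$ into $\ker(d+Na)$. It follows that $\dim H(Q^2,d+Na)\ge\dim H(Q^2,d)=8$.
\end{proof}

\section{An upper bound}\label{sec:upper}

\begin{proposition}\label{prop:66}
The dimension of $\Js(D)$ is at most $66$.
\end{proposition}

\subsection{Exact triangles}\label{sec:triangles}

We modify $D$ near the edge between $p_1$ and $p_2$, keeping the names \eqref{eq:names}. Let $L_1$ be the planar web in which this edge is replaced by one between $x$ and $y$. Let $K_0$ be obtained by deleting the edge from $D$, so that $p_1$ and $p_2$ merge to form a face $p$. Let $K_1$ be obtained by deleting the new edge from $L_1$, so that $x$ and $y$ merge.

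By the octahedral diagram of \cite[section 1]{KMtri}, there is a web $K_2$, with one crossing, and there are exact triangles
\begin{gather*}
\cdots\to\Js(L_1)\xrightarrow{\ \zeta\ }\Js(K_0)\to\Js(K_2)\to\cdots,\\
\cdots\to\Js(K_2)\to\Js(K_1)\to\Js(D)\to\cdots.
\end{gather*}
The map $\zeta$ is induced by the standard foam that unzips the new edge. The composite $\Js(K_0)\to\Js(K_2)\to\Js(K_1)$ is the saddle map $\zeta'$. Therefore
\begin{equation}\label{eq:bound}
\dim\Js(D)\le\dim\Js(L_1)+\dim\Js(K_0)+\dim\Js(K_1)-2\rank\zeta-2\rank\zeta'.
\end{equation}

By Euler's formula, a connected bridgeless planar web with fewer than $20$ vertices has a face with at most four sides. The relations of \cite[section 6]{KM} then show inductively that \eqref{eq:conj} holds for all planar webs with fewer than $20$ vertices. This covers $K_0$ and $K_1$, and also $L_1$, which has a square face.

To count colorings, omit the adjacency $p_1\sim p_2$ from \eqref{eq:names}, and work up to permutation of the colors. When $p_1\ne p_2$, Proposition~\ref{prop:rep} gives $4$ colorings with $x=y$ and $6$ with $x\ne y$. When $p_1=p_2$ and $x=y$ there are $2$, which differ by exchanging $q_1$ and $q_2$. When $p_1=p_2$ and $x\ne y$, each pair $(x_i,y_i)$ has three possible colorings. A choice extends if and only if the two pairs differ, and then uniquely, so there are $6$. Thus
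\begin{equation}\label{eq:dims}
\dim\Js(L_1)=72,\qquad\dim\Js(K_0)=48,\qquad\dim\Js(K_1)=36.
\end{equation}

\subsection{Foams from sets of faces}

Let $S$ be a set of pairwise non-adjacent faces of $K_0$. Let $\Sigma_S$ be the foam from $\emptyset$ to $K_0$ formed from $[0,1]\times K_0$ by attaching a floor $\{0\}\times f$ for each face $f\notin S$. Foams of this kind also underlie the lower bound of $58$ mentioned in \cite{KM}. Write $\bar\Sigma_S$ for the reversed cobordism.

\begin{lemma}\label{lem:factor}
If $S$ contains exactly one of $x$ and $y$, then $\Js(\Sigma_S)$ lies in the image of $\zeta$. If it contains both, then $\Js(\bar\Sigma_S)$ factors through $\zeta'$. The same holds when dots are added.
\end{lemma}

\begin{proof}
Suppose $x\in S$, so that $p\notin S$. By an isotopy, raise the floor of $p$ to make a ridge running from $x$ to $y$. In a horizontal slice below the crest, $p$ is divided in two by a channel that opens into $x$. If $y\notin S$, the channel ends at the wall of $y$. The slice is then $L_1$, and the foam above it is the unzipping cobordism. If $y\in S$, the channel opens into $y$ too. The slice is then $K_1$, and the foam above it is a saddle. Dots can be moved below the slice.
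\end{proof}

For disjoint sets $S$ and $T$, consider the closed foam $\Sigma_S\cup\bar\Sigma_T$. It lies in a $3$-sphere, so its self-intersection is zero. The web $K_0$ has $18$ vertices and $11$ faces. So the foam has Euler number $13-|S|-|T|$, and it has $36-\sum_{f\in S\cup T}|f|$ tetrahedral points, where $|f|$ is the number of sides of $f$. By \cite[Proposition 2.6 and section 5.1]{KM}, the moduli space of action $\kappa$ used to evaluate the foam has formal dimension $8\kappa+\delta$, where
\[
\delta=-5+\tfrac12\sum_{f\in S\cup T}(|f|-2).
\]
In $K_0$ the face $p$ has six sides, $x$ and $y$ have four, and the others have five.

Let $M_{S,T}$ be the moduli space with $\kappa=0$. We describe it as in section~\ref{sec:labelings}, giving the real axis to the region that contains the faces of $T$. The faces of $S$ then share a line $\ell\subset\R^3$. The remaining faces have lines in $\ell^\perp$, orthogonal for adjacent faces. In each case below, the remaining faces span a forest in the dual graph with $\delta-2$ components. So $M_{S,T}$ is an $(\RP^1)^{\delta-2}$-bundle over $\RP^2$, and its Zariski tangent spaces have dimension $\delta$. It is therefore regular.

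A dot on an edge between a face $f$ and a face of $T$ corresponds to $w_1$ of the tautological line of $f$. We denote this class by $[f]$. With $\delta$ dots, the foam evaluates to the product of the corresponding classes on $M_{S,T}$. With fewer dots it evaluates to zero. A matrix of pairings between dotted foams is thus block triangular, and \emph{its rank is at least the rank of the part with exactly $\delta$ dots.}

\subsection{The two ranks}

\begin{lemma}\label{lem:35}
The rank of $\zeta$ is at least $35$.
\end{lemma}

\begin{proof}
Take $T=\{p,x',y'\}$, and let $S$ run through the six sets
\[
\{y,x_1,x_2\},\ \{x,y_1,y_2\},\ \{x,y_1,q_2\},\ \{y,x_1,q_2\},\ \{x,y_2,q_1\},\ \{y,x_2,q_1\}.
\]
In each case $\delta=4$ and the forest has two components.

Let $M_0$ be the space of pairs of orthogonal frames of lines $(q_i,x_i,y_i)$ in $\R^3$ with $q_1\perp q_2$. It is an $(\RP^1)^2$-bundle over the flag manifold. Its cohomology has dimension $24$ and is generated by $[q_1],[q_2],[x_1],[x_2]$, with $[y_i]=[q_i]+[x_i]$.

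Let $M$ be the space in which we also choose lines $x\perp x_1,x_2$ and $y\perp y_1,y_2$. This connected $5$-manifold is the real blow-up of $M_0$ along the two disjoint sections $\{x_1=x_2\}$ and $\{y_1=y_2\}$. So $H^*(M)$ has dimension $24+6+6=36$. It is generated by $H^*(M_0)$ and the classes of the exceptional hypersurfaces, which are $[x]+[x_1]+[x_2]$ and $[y]+[y_1]+[y_2]$. In particular it is generated by the classes of dots.

The six spaces $M_{S,T}$ are hypersurfaces in $M$. The first two are the exceptional ones. The other four are the proper transforms of the loci $x_1\perp q_2$, $y_1\perp q_2$, $x_2\perp q_1$ and $y_2\perp q_1$. The classes of these loci in $M_0$ are
\[
[x_1]+[q_2],\quad[y_1]+[q_2],\quad[x_2]+[q_1],\quad[y_2]+[q_1],
\]
which span $H^1(M_0)$. So the classes of the six hypersurfaces span $H^1(M)$, and they generate the ideal $H^{>0}(M)$, of dimension $35$. By Poincar\'e duality, the pairings with four dots between the $\Sigma_S$ and $\bar\Sigma_T$ have rank $35$. The result follows from Lemma~\ref{lem:factor}.
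\end{proof}

\begin{lemma}\label{lem:10}
The rank of $\zeta'$ is at least $10$.
\end{lemma}

\begin{proof}
Take $T=\{x_1,x_2,y'\}$ and $S_i=\{x,y,q_i\}$. We use the foams $\Sigma_T\cup\bar\Sigma_{S_i}$, to which the description above applies equally. Here $\delta=3$ and the forest is a tree. The lines $(x,p,y_1)$ identify each $M_{S_i,T}$ with the flag manifold. So the dots define a homomorphism from a polynomial ring to $\mathcal A\oplus\mathcal A$ whose image contains the diagonal. The pairings with three dots have rank equal to the dimension of this image.

We have $q_1=x$ on the first flag manifold and $q_1=p$ on the second. So $[q_1]+[x]$ maps to $(0,[y_1])$. The ideal generated by $[y_1]$ in $\mathcal A$ has dimension $4$. The image therefore has dimension at least $6+4$, and Lemma~\ref{lem:factor} applies.
\end{proof}

Substituting \eqref{eq:dims} and these two lemmas in \eqref{eq:bound} gives $\dim\Js(D)\le156-70-20=66$. This proves Proposition~\ref{prop:66}.

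\section{Proofs of the theorems, and further consequences}\label{sec:proofs}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
By Corollary~\ref{cor:68} and Proposition~\ref{prop:66}, case (i) of Proposition~\ref{prop:two} holds. Let $Q$ be a minimal model of $Q(K)$, of rank $n=\dim\Js(K)$. Tensoring $Q$ with $[\Lambda\to\F]$ gives the cone of the projection $Q\to Q/\m Q$. Tensoring it with $[\F\to\Lambda]$ gives the cone of the inclusion of $NQ$ in $Q$. So Proposition~\ref{prop:kunneth} gives
\[
\Js(K\#D)\cong\Js(K)^{8}\oplus H(\m Q)\oplus H(Q/NQ).
\]
By \eqref{eq:ranks}, the dimension is $10n+2k+2k'$.

The dots at $w$ make $\Js(K)$ a module over the local algebra $\mathcal A$ of \eqref{eq:flag} \cite[section 5.2]{KM}. By Nakayama's lemma, this module is generated by $k'$ elements and its dual by $k$ elements. So $k$ and $k'$ are at least $n/6$, which gives the inequality.
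\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:rep} gives $\tau(D)=60$. Apply Theorem~\ref{thm:sum} to the theta graph, for which $n=6$ and $k=k'=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
Let $K'$ be the original bridgeless web. Theorem~\ref{thm:sum}, the non-vanishing theorem and \eqref{eq:lower} give
\[
\dim\Js(K)\ge(32/3)^m\max\{\tau(K'),1\}.
\]
Since $\tau(K)=10^m\tau(K')$, the first statement follows.

The dual of a $3$-connected planar web is a $3$-connected triangulation. Richmond and Wormald \cite{RW} showed that a random such triangulation with $2n$ faces contains at least $c'n$ copies of any fixed one, for some $c'>0$, with probability tending to $1$. Take the fixed triangulation to be the icosahedron. Its copies fill disks bounded by $3$-cycles. Such cycles cannot cross, so for large $n$ the disks have disjoint interiors. Each is dual to a dodecahedron inserted at a vertex, and the first statement applies.
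\end{proof}

\subsection{The Tutte relation and generation by foams}\label{sec:further}

Tait colorings satisfy the Tutte relation $\tau(D)-\tau(L_1)+\tau(K_0)-\tau(K_1)=0$. By \eqref{eq:dims}, the corresponding sum for $\dim\Js$ is $64-72+48-36=4$. So $\dim\Js$ does not satisfy this relation, even for planar webs.

Kronheimer and Mrowka asked in \cite[section 8.2]{KM} whether $\Js(K)$ is spanned by the classes of foams with boundary $K$ whenever $K$ is planar. A positive answer would also have implied the four-color theorem.

\begin{corollary}
The classes of foams with boundary $D$ do not span $\Js(D)$.
\end{corollary}

\begin{proof}
In \cite{KMdef}, the complex for $\Js(K)$ and the maps induced by foams are obtained by setting $T_i=1$ in a theory of finitely generated free complexes over $\F[T_1^{\pm1},T_2^{\pm1},T_3^{\pm1}]$. For planar $K$, the homology of the deformed complex has rank $\tau(K)$.

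Localize the deformed complex of $D$ at $T_i=1$ and remove contractible summands. By Theorem~\ref{thm:main}, what remains is free of rank $64$, with a differential that vanishes at $T_i=1$. If foams spanned $\Js(D)$, this module would be generated by cycles, by Nakayama's lemma. Its homology would then have rank $64$ rather than $60$.
\end{proof}

To deduce the four-color theorem from the non-vanishing theorem, it would be enough to show directly that $\tau(K)=0$ implies $\Js(K)=0$ for planar $K$. Our results do not rule out such an argument. They do show that it cannot proceed through a bound on $\dim\Js(K)$ by a constant multiple of $\tau(K)$ that holds for all planar webs.

\begin{thebibliography}{99}
\small

\bibitem{B1} D. Boozer, Computer bounds for Kronheimer--Mrowka foam evaluation, arXiv:1908.07133.

\bibitem{B2} D. Boozer, The combinatorial and gauge-theoretic foam evaluation functors are not the same, preprint.

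\bibitem{Don} S. K. Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge University Press, 2002.

\bibitem{Kaw} T. Kawasaki, The index of elliptic operators over $V$-manifolds, \emph{Nagoya Math. J.} 84 (1981), 135--157.

\bibitem{KR} M. Khovanov and L.-H. Robert, Foam evaluation and Kronheimer--Mrowka theories, \emph{Adv. Math.} 376 (2021), 107433.

\bibitem{KS} M. Khovanov and P. Seidel, Quivers, Floer cohomology, and braid group actions, \emph{J. Amer. Math. Soc.} 15 (2002), 203--271.

\bibitem{KMunknot} P. B. Kronheimer and T. S. Mrowka, Khovanov homology is an unknot-detector, \emph{Publ. Math. IH\'ES} 113 (2011), 97--208.

\bibitem{KMsing} P. B. Kronheimer and T. S. Mrowka, Knot homology groups from instantons, \emph{J. Topol.} 4 (2011), 835--918.

\bibitem{KMtri} P. B. Kronheimer and T. S. Mrowka, Exact triangles for $\SO(3)$ instanton homology of webs, \emph{J. Topol.} 9 (2016), 774--796.

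\bibitem{KM} P. B. Kronheimer and T. S. Mrowka, Tait colorings, and an instanton homology for webs and foams, \emph{J. Eur. Math. Soc.} 21 (2019), 55--119; arXiv:1508.07205.

\bibitem{KMdef} P. B. Kronheimer and T. S. Mrowka, A deformation of instanton homology for webs, \emph{Geom. Topol.} 23 (2019), 1491--1547.

\bibitem{KMsu3} P. B. Kronheimer and T. S. Mrowka, $\mathit{SU}(3)$ instanton homology for webs and foams, arXiv:2505.02755.

\bibitem{Lov} L. Lov\'asz, On the Shannon capacity of a graph, \emph{IEEE Trans. Inform. Theory} 25 (1979), 1--7.

\bibitem{LMP} G. Lusztig, J. Milnor and F. P. Peterson, Semi-characteristics and cobordism, \emph{Topology} 8 (1969), 357--359.

\bibitem{RW} L. B. Richmond and N. C. Wormald, Random triangulations of the plane, \emph{European J. Combin.} 9 (1988), 61--71.

\bibitem{Xie} Y. Xie, $\mathfrak{sl}(3)$ Khovanov module and the detection of the planar theta-graph, arXiv:1809.04742.

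\bibitem{Zh} Z. Zhuang, The dimension of Kronheimer--Mrowka instanton homology group for plane trivalent graphs, arXiv:2202.13091.

\end{thebibliography}

\end{document}
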